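\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\rate}{\mathsf{r}}
\newcommand{\step}[2]{\par\medskip\noindent\textit{Step }#1. #2\par\nopagebreak\smallskip}

\begin{document}

\title[Large deviation principle for the chemical distance]{The large deviation principle for the chemical distance in supercritical Bernoulli percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be the graph distance in supercritical bond percolation on $\Z^d$, and let $\mu$ be its time constant. We determine the exponential order of $\P(t\le D(0,x)<\infty)$ for every $d\ge2$, every $p\in(p_c,1)$ and deviations of every size, uniformly in $x$. The rate function was known to exist only for $d\ge3$ and small deviations. In the plane it is exactly linear:
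\[
\P\bigl(t\le D(0,x)<\infty\bigr)=\exp\bigl(-\kappa\,(t-\mu(x))_++o(t)\bigr),
\]
where $\kappa>0$ depends only on $p$. A full large deviation principle for the distance between two points follows in all dimensions.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

We study the probability that two points of a supercritical percolation cluster are joined only by abnormally long paths.

Fix $d\ge2$ and $p\in(p_c(d),1)$. Under $\P$, the nearest-neighbor edges of $\Z^d$ are independently \textit{open} with probability $p$ and \textit{closed} otherwise. We write $\cC(x)$ for the open cluster of $x$, $\cC_\infty$ for the infinite cluster, and $x\lra y$ when $y\in\cC(x)$. The \textit{chemical distance} $D(x,y)$ is the least number of edges in an open path from $x$ to $y$, and is infinite if there is no such path. A minimizing path is a \textit{geodesic}.

Antal and Pisztora \cite{AP} showed that $D$ is comparable to the $\ell^1$ distance, up to exponentially unlikely events. Garet and Marchand constructed a norm $\mu\ge\|\cdot\|_1$ giving the first order of $D$ \cite{GM04}, and then proved the following bound.

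\begin{prop}[\cite{GM07}]\label{GM}
For every $\eps>0$ there are $C,c>0$ such that
\[
\forall x\in\Z^d\qquad \P\bigl(0\lra x,\ |D(0,x)-\mu(x)|\ge\eps\mu(x)\bigr)\le Ce^{-c\|x\|_1}.
\]
\end{prop}

The next question is whether these probabilities have an exact exponential rate. For the lower tail this follows from the FKG inequality, as observed in \cite{GM07}. The upper tail is harder, because the event $\{t\le D(0,x)<\infty\}$ is not monotone and two copies of it cannot simply be concatenated. To our knowledge, the best result is that of Dembin and Nakajima. Let $\mathcal A_{s,y}(n)$ be the event that, for some $k\ge sn$, the set $\{v:D(0,v)=k\}$ is a single vertex (a \textit{cut-point}) within $\ell^\infty$ distance $n^{1-1/(6d)}$ of $ny$.

\begin{prop}[\cite{DN}]\label{DN}
Let $d\ge3$. Then $-\frac1n\log\P(\mathcal A_{s,y}(n))$ converges to a finite convex function $I_{\rm cut}(s,y)$. For each $x\ne0$ there is $\xi_0(x)>0$ such that, for $0<\xi<\xi_0(x)$ and $t=(1+\xi)\mu(x)$,
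\[
\lim_{n\to\infty}\tfrac1n\log\P\bigl(tn<D(0,\lfloor nx\rfloor)<\infty\bigr)=-\inf\{I_{\rm cut}(s,y):s+\mu(x-y)\ge t\}.
\]
\end{prop}

They point out an obstruction behind each of the two restrictions. For large $\xi$, the traps around the two endpoints may meet and share closed edges. For $d=2$, a closed wall across the route has a cost of the same order as a trap, so global scenarios compete with local ones. We remove both restrictions.

Let us define the rate function. For $y\in\Z^d$ with $y_1\ge1$, a \textit{bridge} from $0$ to $y$ is a finite cluster containing $0$ and $y$ whose other vertices $v$ all satisfy $0<v_1<y_1$. For $s\ge0$, put
\[
\beta(s,y)=-\log\P\bigl(\cC(0)\text{ is a bridge from $0$ to $y$},\ D(0,y)\ge s\bigr).
\]
For $s,t\ge0$ and $x,y\in\R^d$, set
\begin{align}
I(s,y)&=\inf\Bigl\{\sum_i\theta_i\beta(s_i,y^i):\ \theta_i>0,\ \sum_i\theta_is_i\ge s,\ \sum_i\pm\theta_iy^i=y\Bigr\},\label{defI}\\
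J(t,x)&=\inf\{I(s,y):\ s+\mu(x-y)\ge t\},\qquad \kappa=I(1,0).\label{defJ}
\end{align}
In \eqref{defI} the sums are finite and the signs are arbitrary. We will see that $0<\kappa<\infty$, and that $J(\cdot,x)$ is continuous, vanishes on $[0,\mu(x)]$ and is strictly increasing afterwards.

\begin{theorem}\label{main}
For every $d\ge2$ and $p\in(p_c(d),1)$,
\[
\lim_{t\to\infty}\ \sup_{x\in\Z^d\setminus\{0\}}\ \frac1t\Bigl|\log\P\bigl(t\le D(0,x)<\infty\bigr)+J(t,x)\Bigr|=0 .
\]
\end{theorem}

The lower bound on the probability is proved in Section~\ref{slow}, by building a trap out of bridges. The upper bound for $d\ge3$ is proved in Section~\ref{shigh}. As in \cite{DN}, we first reduce the problem to two geodesics lying in finite clusters. To handle their interaction, we cover them by cubes and reconnect all the pieces in each cube into a single path. The displacement of this path depends only on the parity of the number of pieces, and an Eulerian argument then shows that two traps never do better than one. We also check that $I=I_{\rm cut}$, so the formula of Proposition~\ref{DN} holds for every $\xi>0$.

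Section~\ref{splane} treats the plane, where the variational problem can be solved.

\begin{theorem}\label{planar}
If $d=2$, then $J(t,x)=\kappa\,(t-\mu(x))_+$. In particular, for every $\xi>0$,
\[
\lim_{\|x\|_1\to\infty}\frac{\log\P\bigl((1+\xi)\mu(x)\le D(0,x)<\infty\bigr)}{\xi\mu(x)}
=\lim_{t\to\infty}\frac{\log\P\bigl(t\le D(0,e_1)<\infty\bigr)}{t}=-\kappa .
\]
\end{theorem}

Thus one unit of delay has the same price in every direction and at every size. The reason is that parallel walls can be stacked into a labyrinth, so a wall of $\mu$-length $l$ must cost at least $\kappa l$. On the other hand, walls of total $\mu$-length $l$ delay a geodesic by at most $l$, since it can pass on either side of them.

Finally, in Section~\ref{sldp} we combine Theorem~\ref{main} with the classical argument for the lower tail.

\begin{theorem}\label{ldp}
Let $d\ge2$, $p\in(p_c(d),1)$, and let $x_n\in\Z^d$ satisfy $x_n/n\to x\ne0$. Under $\P(\,\cdot\mid0\lra x_n)$, the variables $D(0,x_n)/n$ satisfy the large deviation principle at speed $n$ with a good rate function. This function is infinite below $\|x\|_1$, is finite, convex and strictly decreasing on $[\|x\|_1,\mu(x)]$, and equals $J(\cdot,x)$ on $[\mu(x),\infty)$.
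\end{theorem}

We do not decide whether $J(\cdot,x)$ is linear beyond $\mu(x)$ when $d\ge3$. A linear upper tail rate function was recently found for the frog model \cite{CKN}, by other methods.

The three theorems use Proposition~\ref{GM} but no result of \cite{DN}. However, the form of \eqref{defJ} and the idea of the reduction in Section~\ref{sred} come from that paper. Other ideas are borrowed as follows. Bridges go back to Hammersley and Welsh \cite{HW}, and the path rotations of Lemma~\ref{cube} to P\'osa \cite{Po}. Localizing an upper bound by compactness and a Vitali covering is the scheme used by Cerf \cite{Ce} for surfaces. Assembling independent copies of the cells of an atypical configuration is the strategy of Basu, Ganguly and Sly \cite{BGS} for first-passage percolation with bounded weights.

\section{Notations and preliminary results}

\subsection{Conventions and local modifications}
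We write $\|\cdot\|$ for the supremum norm; distances and diameters refer to it unless they are called chemical. Paths are self-avoiding, whereas walks need not be. We put $\cB(v,k)=\{w:D(v,w)\le k\}$. The constants $C,c>0$ may change from line to line. They never depend on $n$, nor on a small parameter that they multiply. The symbols $O$ and $o$ refer to $n\to\infty$ with the other parameters fixed. For a sequence of events, put
\[
\rate(E_n)=\limsup_{n\to\infty}\tfrac1n\log\P(E_n).
\]

Suppose that a map $\Phi$ from an event $E$ to an event $E'$ changes only edges in a set $X(\omega)$ of at most $k$ edges, and that the knowledge of $\Phi(\omega)$ leaves at most $N$ possibilities for $X(\omega)$. Then
\[
\P(E)\le N\bigl(2/\min(p,1-p)\bigr)^k\,\P(E').
\]
We say that this modification has \textit{cost} at most $\log N+Ck$.

We also use the following \textit{compactness principle}. If $X_n$ is defined on $E_n$ and takes values in a compact metric space, there is a point $\zeta$ such that $\rate(E_n\cap\{X_n\in O\})=\rate(E_n)$ for every neighborhood $O$ of $\zeta$. Otherwise a finite subcover would give a contradiction. The principle applies to walks of length $O(n)$ starting within $O(n)$ of the origin: once time and space are divided by $n$, they are $1$-Lipschitz curves. Two such curves are \textit{$\eta$-close} if their durations, and their positions at all common times, differ by at most $\eta$.

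\subsection{Exponential inequalities}
By \cite[(4.9)]{AP}, there is $\rho$ such that
\begin{equation}\label{AP}
\P\bigl(l\le D(0,x)<\infty\bigr)\le Ce^{-cl}\qquad\text{for } l\ge\rho\|x\|_1 .
\end{equation}
We need the classical bounds (see \cite[Section 2.2]{GM07})
\begin{equation}\label{fin}
\P\bigl(r\le\operatorname{diam}\cC(0)<\infty\bigr)\le Ce^{-cr},\qquad
\P\bigl(\cC_\infty\cap[-r,r]^d=\varnothing\bigr)\le Ce^{-cr}.
\end{equation}
Proposition~\ref{GM}, together with \eqref{AP} when $\|x\|/r$ is small, gives
\begin{equation}\label{dev}
\P\bigl(0\lra x,\ |D(0,x)-\mu(x)|\ge\eps r\bigr)\le C_\eps e^{-c_\eps r}\qquad\text{for } r\ge\|x\|.
\end{equation}

Let $\eps\le1/4$ and let $K$ be a large integer. A vertex is \textit{$K$-connected} if an open path joins it to a vertex at distance $K$. The box $Ka+[0,K)^d$, $a\in\Z^d$, is \textit{good} if:
\begin{itemize}
\item each point of $Ka+[-K,2K)^d$ is within $\eps K$ of a $K$-connected vertex;
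\item any two $K$-connected vertices $u,v$ of $Ka+[-K,2K)^d$ satisfy $D(u,v)\le\mu(u-v)+\eps K$.
\end{itemize}
Otherwise it is \textit{bad}. This depends only on the edges within $CK$ of the box. Hence, by \eqref{fin} and \eqref{dev}, for $K$ large,
\begin{equation}\label{bad}
\P(k\text{ given boxes are all bad})\le e^{-c_\eps Kk}.
\end{equation}
Suppose that all boxes meeting a segment $[u,v]$ are good, and let $u',v'$ be $K$-connected vertices within $K$ of $u,v$. Moving along the segment in steps of size at most $K/2$, we find an open path from $u'$ to $v'$ which stays within $CK$ of the segment and has length at most
\begin{equation}\label{chain}
\mu(u-v)+C\eps\|u-v\|+CK.
\end{equation}
Put $K_n=\lceil\log^2n\rceil$. By \eqref{bad} and a union bound, for all $\eps$ and $A$ there is $A'$ such that, for $K=K_n$ and $n$ large,
\begin{equation}\label{fewbad}
\P\bigl(\text{more than $A'n/K_n$ bad boxes meet }[-n^2,n^2]^d\bigr)\le e^{-An}.
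\end{equation}

\subsection{Some properties of the rate function}
Gluing a bridge from $0$ to $y$ and a translated bridge from $y$ to $y+y'$ gives a bridge from which both can be recovered. Its closed boundary edges are among those of the two parts. Therefore
\begin{equation}\label{glue}
\beta(s+s',y+y')\le\beta(s,y)+\beta(s',y').
\end{equation}

\begin{lemma}\label{IJ}
The function $I$ is positively homogeneous, subadditive, Lipschitz, nondecreasing in $s$ and even in $y$. Moreover,
\[
I\le\beta,\qquad I(s,y)\ge\kappa s,\qquad c(s+\|y\|)\le I(s,y)\le C(s+\|y\|).
\]
The function $J$ is positively homogeneous, Lipschitz, even in $x$, and strictly increasing in $t\ge\mu(x)$. It satisfies $c(t-\mu(x))_+\le J(t,x)\le\kappa(t-\mu(x))_+$.
\end{lemma}

\begin{proof}
Homogeneity, subadditivity, monotonicity, evenness and $I\le\beta$ follow from \eqref{defI}. Bridges ending at $e_1$ and at $2e_1+e_j$ give the upper bound on $I$, and hence the Lipschitz property. Next, $2\kappa s=I(2s,0)\le I(s,y)+I(s,-y)$. By \eqref{glue}, \eqref{AP} and \eqref{fin},
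\[
e^{-k\beta(s,y)}\le e^{-\beta(ks,ky)}\le Ce^{-ck(s+\|y\|)}
\]
for every $k$. This gives the lower bound for $\beta$, and so for $I$.

In particular the infimum in \eqref{defJ} is attained. Let $t'>t\ge\mu(x)$ and let $(s,y)$ be optimal for $t'$. For $\theta<1$ close to $1$, the pair $(\theta s,\theta y)$ is admissible for $t$, so $J(t,x)\le\theta J(t',x)<J(t',x)$. A change in $(t,x)$ can be compensated by a proportional increase of $s$, so $J$ is Lipschitz. The other assertions are immediate.
\end{proof}

If $\|x\|_1\ge t$, then $J(t,x)=0$ and the probability in Theorem~\ref{main} is at least $\P(0\in\cC_\infty)^2$. By compactness and Lemma~\ref{IJ}, the theorem therefore reduces to the following statement: if $x_n\in\Z^d\setminus\{0\}$ and $x_n/n\to x\in\R^d$, then
\begin{equation}\label{goal}
\tfrac1n\log\P(\cU_n)\to-J(1,x),\qquad\text{where }\cU_n=\{n\le D(0,x_n)<\infty\}.
\end{equation}
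Such a sequence is fixed in Sections~\ref{slow}--\ref{splane}. We allow $x=0$.

\subsection{Covering a curve by cubes}
A limit of geodesics may run several times along the same arc, and may spend a positive time without moving. The next lemma separates these two behaviors.

\begin{lemma}\label{cover}
Let $T$ be a finite disjoint union of compact intervals, let $g:T\to\R^d$ be $1$-Lipschitz on each of them, and let $\eps>0$ be small. There are finitely many disjoint cubes $Q=z_Q+[-r_Q,r_Q]^d$ with $r_Q\le1$, each called either \emph{flat} or \emph{residual}, and finitely many disjoint closed intervals of $T$, called \emph{passages}, with the following properties. Each passage is mapped into the interior of one cube, the cube $Q$ has $m_Q\ge1$ passages, and:
\begin{enumerate}
\item[(i)] The passages cover $T$ up to measure $C\eps$. Outside the passages of flat cubes, $g$ has length at most $C\eps$.
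\item[(ii)] $\sum_{Q\ \rm flat}m_Qr_Q\le C$ and $\sum_{Q\ \rm residual}m_Qr_Q\le C\eps$.
\item[(iii)] Each flat cube has an \emph{axis} $[z_Q-y_Q/2,z_Q+y_Q/2]$ with $\|y_Q\|=2r_Q$. The set $g(T)\cap Q$ lies within $\eps r_Q$ of the axis. On each passage of $Q$, the map $g$ is within $\eps r_Q$ of one of the two affine parametrizations of the axis.
\item[(iv)] If the image of a component of $T$ meets a flat cube $Q$, then it contains $z_Q$, and this component contains a passage of $Q$.
\end{enumerate}
The constant $C$ depends only on $d$ and on an upper bound for the measure of $T$.
\end{lemma}

\begin{proof}
Let $T'$ be the set of interior times at which $g'$ exists and is not zero, and let $\nu$ be the image under $g$ of Lebesgue measure on $T'$. By the area formula \cite[Section 3.2]{Fe}, $\nu$ is absolutely continuous with respect to $\mathcal H^1$, and $\mathcal H^1$-almost every point has finitely many preimages, all in $T'$. A pair $(t,t')$ with $g(t)=g(t')$ and nonparallel derivatives is isolated among the solutions of $g(t)=g(t')$, so there are only countably many such pairs. Thus $\nu$-almost every $z$ has finitely many preimages $t_1,\dots,t_m$, at which the derivatives are nonzero and parallel.

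Take such a $z$ and put $v_i=\|g'(t_i)\|$. For all small $r$, compactness and differentiability show that the preimage of $z+[-r,r]^d$ is contained in the \textit{long intervals} $\{|t-t_i|\le(1+\eps/2)r/v_i\}$. They also show that (iii) and (iv) hold with the passages $\{|t-t_i|\le(1-\eps/2)r/v_i\}$. By the Vitali--Besicovitch theorem \cite[Section 2.8]{Fe}, finitely many disjoint such cubes carry all the mass of $\nu$ except $\eps^2$. These are the flat cubes.

Each of their passages has duration at least $r_Q$, which gives the first half of (ii). The long intervals exceed the passages by a total measure at most $C\eps$. Outside the long intervals, $g$ avoids the flat cubes, and so has length at most $\eps^2$. This gives the second half of (i).

Up to measure $\eps$, the complement of the long intervals is a union of $N$ compact intervals, whose images are at positive distance from the flat cubes. For a small $h>0$, cut these intervals into at most $\eps/h+N$ pieces whose images have diameter at most $\eps h$. Take a uniformly shifted grid of mesh $h$, and discard the pieces whose image meets a hyperplane of the grid. The expected measure discarded is at most $C\eps$; fix a shift achieving this. The remaining pieces and the grid cubes containing them, shrunk slightly so as to be disjoint, are the residual passages and cubes. They satisfy $\sum m_Qr_Q\le\eps+Nh$, and we take $h$ small.
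\end{proof}

\section{Construction of a trap: The lower bound in Theorem~\ref{main}}\label{slow}

We prove that $\liminf\frac1n\log\P(\cU_n)\ge-J(1,x)$ for every $d\ge2$. Passing to subsequences and using the symmetry $v\mapsto-v$, we may assume that the first coordinate of $x_n$ is nonpositive.

\step{1}{Choice of constants.}
Fix $\eps>0$. Take a nearly optimal $(s,y)$ in \eqref{defJ} with $s+\mu(x-y)>1$, and a nearly optimal sum in \eqref{defI}. After a small perturbation, both signs occur and the $\theta_i$ are integer multiples of one number $\theta>0$. Grouping the terms of each sign by \eqref{glue}, we obtain $(s',y')$ and $(s'',y'')$ such that
\begin{equation}\label{choice}
\theta\beta(s',y')+\theta\beta(s'',y'')<J(1,x)+\eps,\qquad
\theta(s'+s'')+\mu\bigl(x-\theta y'+\theta y''\bigr)>1 .
\end{equation}
For $R$ large, the first inequality survives if $\beta$ counts only bridges of diameter at most $R$.

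For $w\in\R^d$ with $w_1=0$, let $\mathcal V$ be the polygonal line through the points
\[
0,\qquad\theta y',\qquad\theta y'+w,\qquad q=\theta y'+w-\theta y''.
\]
Its first and last segments can meet only if $w$ is a nonnegative combination of $y''$ and $-y'$, which confines $w$ to a half-line. Its last segment contains $x$ for at most one $w$. So we can choose $w$, as small as we like, such that $\mathcal V$ is a simple arc whose last segment avoids $x$.

Now take $\delta>0$ small. Then $[q-\delta e_1,q]$ avoids the first segment, $[x-\delta e_1,x]$ avoids the last one, and the points $q-\delta e_1$ and $x-\delta e_1$ are not on $\mathcal V$. Join these two points by a polygonal line $\mathcal V'$ disjoint from $\mathcal V$.

\step{2}{Construction of the configuration.}
Let $k=\lfloor\theta n\rfloor$ and $q_n=ky'+\lfloor nw\rfloor-ky''$. Require that $\cC(0)$ be a chain of $k$ bridges of type $(s',y')$, and $\cC(q_n)$ a chain of $k$ bridges of type $(s'',y'')$ starting from $q_n$, all of diameter at most $R$. The chains stay within $O(1)$ of two disjoint segments of $n\mathcal V$. So the two requirements are independent, and they hold together with probability at least $e^{-n(J(1,x)+\eps)}$.

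Given the chains, the edges not touching them keep their original law. With conditional probability bounded away from $0$, these edges have the following two properties.
\begin{itemize}
\item They contain an open path from $q_n-\lfloor\delta n\rfloor e_1$ to $x_n-\lfloor\delta n\rfloor e_1$ within $o(n)$ of $n\mathcal V'$.
\item They contain no open path of length less than $\mu(u-v)-\delta n$ from a vertex $u$ within $\delta n$ of $q_n$ to a vertex $v$ within $\delta n$ of $x_n$.
\end{itemize}
Indeed, the two ends in the first property are $K_n$-connected with probability at least $\P(0\in\cC_\infty)^2$, and all the boxes on the way are good with probability tending to $1$. The second property has probability tending to $1$ by \eqref{dev}.

Join $ky'$ to $ky'+\lfloor nw\rfloor$ by a step $e_1$, a shortest path orthogonal to $e_1$, and a step $-e_1$. Open this path and close the other edges touching its interior vertices. Open also the straight paths of $\lfloor\delta n\rfloor$ steps in the direction $-e_1$ from $q_n$ and from $x_n$. These meet the chains only at $q_n$; here we use that $x_n\ne0$ has a nonpositive first coordinate. The cost is at most $C(\|w\|+\delta)n$.

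Now $0\lra x_n$. Every open path from $0$ to $x_n$ crosses both chains and then travels from one straight path to the other. Hence
\[
D(0,x_n)\ge k(s'+s'')+n\mu(x-q)-C\delta n.
\]
By \eqref{choice} this exceeds $n$ if $w$ and $\delta$ are small. Letting $\delta$, $w$ and $\eps$ tend to $0$ proves the lower bound.

\section{The upper bound for $d\ge3$: Proof of Theorem~\ref{main}}\label{shigh}

Throughout this section $d\ge3$.

\subsection{Thin families}
Let $\sigma$ be a finite family of vertex-disjoint open paths. Its \textit{beads} are the clusters meeting $\sigma$ in the configuration obtained by closing the edges of $\sigma$. The family is \textit{$R$-thin} if its paths are geodesics lying in distinct clusters and no bead has more than $R$ vertices. This property passes to subfamilies, and depends only on the edges within $R+1$ of $\sigma$. We write $C_R$ for constants depending only on $d$, $p$ and $R$.

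Thin families are useful because they can be rerouted freely.

\begin{lemma}\label{reroute}
Let $\sigma$ be $R$-thin and let $\sigma'$ be any finite family of vertex-disjoint lattice paths. Let $X$ contain each vertex, and both ends of each edge, that belongs to exactly one of the two families. By changing only edges within $3R$ of $X$, one can make $\sigma'$ open and $R$-thin.
\end{lemma}

\begin{proof}
Close the edges touching $X$ and the edges of all beads that come within $R$ of $X$. Then open $\sigma'$. A bead of $\sigma'$ with more than one vertex is an old bead at distance more than $R$ from $X$. Two vertices of $\sigma'$ in such a bead were joined by a geodesic piece of $\sigma$ with fewer than $R$ edges. This piece avoids $X$, so it is a piece of $\sigma'$. Thus no bead joins two paths of $\sigma'$, or shortens one of them.
\end{proof}

The next lemma is a version for several clusters of the volume estimate of Kesten and Zhang \cite{KZ}.

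\begin{lemma}\label{volume}
For all $A,B$ there is $A'$ such that, for $n$ large, the following holds outside an event of probability $e^{-An}$. For every pair of disjoint open paths in $[-n^2,n^2]^d$ with total length at most $Bn$, the finite beads $\Delta$ satisfy $\sum_\Delta|\Delta|^{2/3}\le A'n$.
\end{lemma}

\begin{proof}
For a finite set $X$ of vertices, let $W(X)$ be the sum of $|\cC|^{2/3}$ over the finite clusters $\cC$ meeting $X$. We claim that
\begin{equation}\label{W}
\P\bigl(W(X)\ge C|X|+t\bigr)\le C2^{|X|}e^{-ct}.
\end{equation}
The lemma follows, since there are at most $e^{CBn}$ pairs of paths and closing the edges of a given pair costs at most $CBn$.

Use boxes of a large constant size $K$, with $\eps=1/4$, and identify them with sites of $\Z^d$. Clusters of diameter less than $2K$ contribute at most $C|X|$. For a larger finite cluster $\cC$, let $\hat\cC$ be the set of boxes it meets. Let $\partial\hat\cC$ consist of those adjacent to the infinite component of the complement of $\hat\cC$. All the neighbors of a good box of $\hat\cC$ belong to $\hat\cC$, so the boxes of $\partial\hat\cC$ are bad. The set $\partial\hat\cC$ is $*$-connected, that is, connected for $\ell^\infty$ adjacency \cite[Lemma 2.1]{DP}. It contains the first and last box of $\hat\cC$ on each coordinate line, so the Loomis--Whitney inequality gives $|\partial\hat\cC|\ge(|\cC|/K^d)^{2/3}$.

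A box meets at most $K^d$ clusters. So, on the event in \eqref{W}, the union of the sets $\partial\hat\cC$ has $k\ge c_Kt$ boxes. Each $*$-component of this union, of size $j$ say, is within $j$ boxes of a vertex of $X$, and distinct components can be assigned distinct vertices. There are thus at most $2^{|X|}C^k$ possible unions of size $k$, with $C$ depending only on $d$. For $K$ large, \eqref{W} follows from \eqref{bad}.
\end{proof}

\subsection{Thin families in a cube}

\begin{lemma}\label{wires}
Take $k$ distinct vertices on the hyperplane $\{v_i=0\}$, with $k$ odd, and match all but one of them in pairs $\{u,u'\}$. There are vertex-disjoint paths, lying in $\{v_i>0\}$ apart from these vertices, which join the pairs and lead the remaining vertex to a point higher than all other vertices used. Their total length is at most $\sum\|u-u'\|_1+C_k$.
\end{lemma}

\begin{proof}
Place a token on each vertex. Raise all the tokens one layer at a time, and let only one of them move inside each layer. Fix $j\ne i$ and number the tokens by decreasing $j$th coordinate. In layer $q\le k$, move the $q$th token by $3(k-q)e_j$. There is no collision, and afterwards the tokens are at mutual distance at least $3$. In each later layer, join one pair and remove its two tokens. The layers have dimension $d-1\ge2$, so each other token can be avoided by a bounded detour. Finally raise the last token once more.
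\end{proof}

\begin{lemma}\label{tube}
Let $a,b\in\R^d$ with $l=\|b-a\|=b_i-a_i$, and let $0<h\le l$ and $m\ge1$. Let $E_n$ be the event that there is an $R$-thin family of $m$ paths, of total length at least $S$, which lie within $hn$ of $n[a,b]$, stay in the slab $\{\lfloor na_i\rfloor\le v_i\le\lfloor nb_i\rfloor\}$, and each join its two faces. Let $\bar m\in\{0,1\}$ be the parity of $m$. Then, uniformly in $S$,
\[
\log\P(E_n)\le-I\bigl(S,\bar m\,n(b-a)\bigr)+C_R\,mhn+o(n).
\]
\end{lemma}

\begin{proof}
Suppose first that $m$ is odd. Ends lying on the same face are within $Chn$ of each other. By Lemma~\ref{wires}, we can join the first path to the second above the slab, the second to the third below it, and so on, using at most $Cmhn$ edges. We obtain a single path. One of its ends is strictly lowest in the $i$th coordinate, and the other is strictly highest.

Prolong the end with the smaller first coordinate by $Chn$ steps $-e_1$, and the other end by $Chn$ steps $e_1$. The result is still a path, and its ends are now extremal in the first coordinate with a margin greater than $R$. Lemma~\ref{reroute} turns its cluster into a translated bridge, whose ends are at chemical distance at least $S$ and differ by $\pm n(b-a)$ up to $Chn$. The added edges are determined by the $2m$ original ends, so the cost is at most $C_Rmhn+O(\log n)$. We conclude because $\beta\ge I$ and $I$ is even and Lipschitz.

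Suppose now that $m$ is even. Fix $j\ne i$ and $k=\lceil l/h\rceil$. Take $k$ translates of $E_n$ by consecutive multiples of $\lceil10hn\rceil e_j$. They depend on disjoint tubes, so they are independent. On their intersection, add one lattice path of length at most $Cln$ crossing the slab in the next tube. Chain these $km+1$ paths as above, tube after tube, and prolong the ends by $Cln$ steps. Since $\beta(s,\cdot)\ge\kappa s$, we get
\[
k\log\P(E_n)\le-\kappa kS+C_R(kmh+l)n+o(n).
\]
It remains to divide by $k$ and recall that $\kappa S=I(S,0)$.
\end{proof}

In the next lemma the ends of the paths may be buried deep inside the cube.

\begin{lemma}\label{cube}
Let $E_n$ be the event that a given cube of side $ln$ contains an $R$-thin family of $m\ge1$ paths with total length at least $S$. Then, uniformly in $S$,
\[
\log\P(E_n)\le-I(S,0)+C_R\,mln+o(n).
\]
\end{lemma}

\begin{proof}
Orient the paths. Suppose that the last vertex $v$ of a path is not on the face where the first coordinate is largest. Put $w=v+e_1$ and make the following move.
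\begin{itemize}
\item If $w$ is on no path, or is the first vertex of another path, add the edge $vw$.
\item If $w$ is the predecessor of $v$, delete $v$.
\item If $w$ is elsewhere on the same path, add $vw$, delete the edge from $w$ to its successor, and reverse the piece in between.
\item If $w$ is on another path and is not its first vertex, add $vw$ and delete the edge from the predecessor of $w$ to $w$.
\end{itemize}
The result is a family of disjoint oriented paths in the cube, with no new first vertex. Its total length has dropped by at most one. Either two paths have merged, or the last vertex $v$ has been replaced by $w$ or by a neighbor of $w$ other than $v$. In the latter case its first coordinate has increased. The other last vertices are unchanged.

So after at most $mln$ moves all last vertices are on the face. Reverse the orientations and repeat with $-e_1$. We obtain between $1$ and $m$ paths joining opposite faces, of total length at least $S-2mln$. The vertices involved in the moves are covered by $2m$ walks of length at most $2ln$, for which there are at most $e^{Cmln}$ choices. Hence Lemma~\ref{reroute} realizes the new family at cost $C_Rmln$. Apply Lemma~\ref{tube} with $h=l$, and use $I(s,y)\ge\kappa s$.
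\end{proof}

\subsection{Two geodesics in finite clusters}

\begin{prop}\label{two}
Let $y_n/n\to y$, $z_n/n\to z$ and $s_n/n\to s$. Let $E_n$ be the event that $\cC(0)$ and $\cC(x_n)$ are finite and distinct, and that $D(0,y_n)+D(z_n,x_n)=s_n$. Then
\[
\rate(E_n)\le-\min\bigl\{I(s,x+y-z),\ I(s,x-y+z)\bigr\}.
\]
\end{prop}

\begin{proof}
On $E_n$, let $\sigma$ consist of the first geodesics, in a fixed ordering of all paths, from $0$ to $y_n$ and from $z_n$ to $x_n$. Closing edges outside $\sigma$ preserves both $E_n$ and $\sigma$. Let $E_n^R\subset E_n$ be the event that $\sigma$ is $R$-thin.

\step{1}{Reduction to a thin family.}
We show that for all $A,\delta>0$ there is $R$ such that
\begin{equation}\label{thin}
\rate(E_n)\le\delta+\max\{\rate(E_n^R),-A\}.
\end{equation}
Let $G_n$ be the event on which the conclusion of Lemma~\ref{volume} holds with $B=s+1$. On $E_n\cap G_n$ every bead has at most $n^2$ vertices.

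Let $V$ be a large power of $2$, and work on $E_n^V\cap G_n$. There are at most $2A'nV^{-2/3}$ beads with more than $V/2$ vertices. Take one of them, $\Delta$. Let $f$ be the chemical distance from the start of its geodesic, and let $k$ be a median of $f$ on $\Delta$. There are integers $k^-\in[k-\sqrt V,k]$ and $k^+\in[k,k+\sqrt V]$, each taken by $f$ at no more than $\sqrt V$ vertices of $\Delta$. Close the edges of $\Delta$ that touch a vertex of level $k^\pm$, or a vertex of $\sigma$ with level in $[k^-,k^+]$. This concerns at most $C\sqrt V$ edges. Each new bead inside $\Delta$ is a single vertex, or lies in $\{f<k^-\}$, or lies in $\{f>k^+\}$. So it has at most $V/2$ vertices.

Doing this for all these beads closes at most $CnV^{-1/6}$ edges. They are among the $CnV^d$ edges within $V$ of $\sigma$, and $\sigma$ can be read from the new configuration. Hence
\[
\P(E_n^V)\le e^{-An}+\exp\bigl(CnV^{-1/6}\log V\bigr)\,\P(E_n^{V/2}),
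\]
with $C$ independent of $V$. The sum of $V^{-1/6}\log V$ over the powers of $2$ converges. Iterating $O(\log n)$ times, down to a large $R$, gives \eqref{thin}.

\step{2}{Localization in cubes.}
Fix $R$. The compactness principle gives a pair $g$ of curves, from $0$ to $y$ and from $z$ to $x$, with total duration $s$. For any $\eta>0$, we may assume that the rescaled $\sigma$ is $\eta$-close to $g$ without changing $\rate(E_n^R)$. Apply Lemma~\ref{cover} to $g$, and then take $\eta$ small.

Each passage defines a subpath of $\sigma$ in some $nQ$. If $Q$ is flat, choose a coordinate in which $y_Q$ is largest in absolute value. Trim each subpath so that it crosses, in this coordinate, the slab of half-width $(1-2\eps)r_Qn$ centered at $nz_Q$. By (iii), this removes a fraction at most $C\eps$ of its length. If $S_Q$ is the total length kept in $nQ$, then $\sum_QS_Q\ge(s-C\eps)n$.

Delete the edges of $\sigma$ just before and just after these subpaths. By Lemma~\ref{reroute}, the subpaths become an $R$-thin family at cost $O(\log n)$. There are polynomially many choices for $(S_Q)$. For each choice, the existence of such families in the different cubes gives independent events. Apply Lemma~\ref{tube} with $h=C\eps r_Q$ to the flat cubes, and Lemma~\ref{cube} to the residual ones. By (ii), the errors add up to at most $C_R\eps n$. Since $I$ is subadditive, even and Lipschitz, we get
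\begin{equation}\label{signs}
\rate(E_n^R)\le-I\Bigl(s,\sum_{Q\ \rm flat}\pm\,\bar m_Q\,y_Q\Bigr)+C\,C_R\,\eps
\end{equation}
for every choice of the signs.

\step{3}{Choice of the signs.}
Form a multigraph whose vertices are the two ends of each axis, together with four further vertices placed at $0,y,z,x$. Follow the two curves. For each passage in a flat cube, draw an edge along its axis. For each arc before, between or after these passages, draw a \textit{link} between the corresponding vertices. By (i)--(iii), the displacements of the links have total norm at most $C\eps$.

Only the four special vertices have odd degree. This stays true when we delete edges along the axes in pairs, leaving $\bar m_Q$ of them in $Q$. The remaining edges can therefore be partitioned into closed trails and two trails that pair off $0,y,z,x$. For the three possible pairings, we can orient the trails so that the total displacement is, respectively,
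\[
(y-0)+(x-z),\qquad(z-0)+(x-y),\qquad(x-0)+(y-z).
\]
Each of these equals $x\pm(y-z)$. With the signs given by this orientation, the sum in \eqref{signs} is within $C\eps$ of $x\pm(y-z)$. Let $\eps\to0$, and then let $\delta\to0$ and $A\to\infty$ in \eqref{thin}.
\end{proof}

\subsection{End of the proof for $d\ge3$}\label{sred}
By Section~\ref{slow}, $\rate(\cU_n)$ is finite. Fix a small $\eps>0$ and take $K=K_n$. By \eqref{AP} and \eqref{fewbad}, we do not change $\rate(\cU_n)$ by assuming that $D(0,x_n)\le Bn$, with $B$ independent of $\eps$, and that at most $n$ bad boxes meet $[-n^2,n^2]^d$.

\step{1}{Large sets are joined at the typical speed.}
Let $X,X'\subset[-2Bn,2Bn]^d$ each be connected by open edges and have at least $n^{7/4}$ vertices. We claim that there are $y\in X$ and $z\in X'$ with
\begin{equation}\label{free}
D(y,z)\le\mu(y-z)+C\eps n .
\end{equation}
Put $\phi(v)=\sum_b(K+\|v-b\|)^{1-d}$, the sum being over the centers of the bad boxes just counted. For every $b$ we have $\sum_{v\in X}(K+\|v-b\|)^{1-d}\le C|X|^{1/d}$. So some $y\in X$ satisfies
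\[
\phi(y)\le Cn|X|^{-2/3}\le Cn^{-1/6}.
\]
Choose $z\in X'$ in the same way. Let $w$ be uniform in $(y+z)/2+[-\eps n,\eps n]^d$. Considering the solid angle under which a box is seen from $y$, we find that $[y,w]$ meets a bad box with probability at most $C_\eps K^{d-1}\phi(y)=o(1)$. The same holds for $[w,z]$. For some $w$, both segments therefore meet only good boxes. As $y$ and $z$ are $K$-connected, \eqref{chain} gives \eqref{free}.

\step{2}{Sealing the two balls.}
Let $k$ and $k'$ be the least radii, possibly infinite, for which $\cB(0,k)$ and $\cB(x_n,k')$ have at least $n^{7/4}$ vertices. If $k+k'<D(0,x_n)$, take $y$ and $z$ in these balls as in Step~1. Otherwise decrease the radii until $k+k'=D(0,x_n)-1$, and let $y,z$ be the vertices of a geodesic at times $k$ and $k+1$. In both cases the balls are disjoint, have $O(n^{7/4})$ vertices, and
\[
n-\mu(y-z)-C\eps n\le D(0,y)+D(z,x_n)\le Bn .
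\]

There is a nonnegative $j\in[k-n^{7/8},k]$ such that only $O(n^{7/8})$ vertices are at chemical distance $j$ from $0$. Keep a geodesic from $0$ to $y$ open. Close all other edges that leave $\cB(0,j)$ or touch the part of this geodesic outside $\cB(0,j)$. Do the same around $x_n$. We have changed $O(n^{7/8})$ edges, at cost $o(n)$. The clusters of $0$ and $x_n$ are now finite and distinct, while $D(0,y)$ and $D(z,x_n)$ are unchanged.

There are polynomially many values of $y$, $z$ and $D(0,y)+D(z,x_n)$. Keep the most likely ones, and pass to a subsequence which realizes the upper limit and along which they converge after division by $n$. The limits satisfy $s+\mu(y-z)\ge1-C\eps$. Both vectors $w=x\pm(y-z)$ have $\mu(x-w)=\mu(y-z)$, so Proposition~\ref{two} gives $\rate(\cU_n)\le-J(1-C\eps,x)$. Letting $\eps\to0$ proves \eqref{goal} for $d\ge3$.\qed

\subsection{Comparison with cut-points}
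Let us check that $I=I_{\rm cut}$; this is not used elsewhere. On $\mathcal A_{s,y}(n)$, closing the outgoing edges of the cut-point makes $\cC(0)$ finite. By \eqref{AP}, we may assume that the cut-point is at chemical distance $O(n)$. The proof of Proposition~\ref{two}, with one geodesic and hence only two odd vertices in Step~3, gives $I_{\rm cut}(s,y)\ge I(s,y)$.

Conversely, start from a nearly optimal sum for $I(s,y)$ and build the two joined chains of Section~\ref{slow}, with $\theta(s'+s'')>s$. Open the straight path from $q_n$ and close all other edges touching it outside the chain. Its tip is a cut-point. Thus $I_{\rm cut}(s,\tilde y)\le I(s,y)+\eps$ for points $\tilde y$ arbitrarily close to $y$. The finite convex function $I_{\rm cut}(s,\cdot)$ is continuous, which gives the reverse inequality.

\section{The upper bound in the plane: Proof of Theorem~\ref{planar}}\label{splane}

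Now $d=2$. Our aim is to prove that
\begin{equation}\label{goal2}
\rate(\cU_n)\le-\kappa\,(1-\mu(x))_+ .
\end{equation}
Together with Section~\ref{slow} and the bound $J(1,x)\le\kappa(1-\mu(x))_+$, this gives both \eqref{goal} and Theorem~\ref{planar}. We may assume that $\mu(x)<1$. We fix $\kappa'\in(0,\kappa)$ and allow constants to depend on it.

\subsection{Bundles in a rectangle}
A \textit{bundle} in a finite set $\Lambda\subset\Z^2$ is a family of vertex-disjoint open paths in $\Lambda$, called \textit{strands}, together with a function $f:\Lambda\to\Z$ such that:
\begin{itemize}
\item $f$ changes by at most $1$ along each open edge of $\Lambda$;
\item $f$ is injective on the union of the strands.
\end{itemize}
The \textit{mass} of the bundle is the total number of vertices of its strands. Along a strand, $f$ is monotone with unit steps, so strands are geodesics of the configuration restricted to $\Lambda$. Disjoint subpaths of the strands form a bundle in any subset containing them. Two examples will be used: disjoint pieces of one geodesic, and geodesics lying in distinct clusters of $\Lambda$.

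\begin{lemma}\label{seal}
Suppose that $\Lambda$ has $V$ vertices and contains a bundle with at most $m$ strands. At cost $C\sqrt{mV}+Cm\log(2V)$, one can close edges of $\Lambda$ outside the strands so that the cluster in $\Lambda$ of each strand $\sigma$ is contained in $f^{-1}(f(\sigma))$. In particular, these clusters become distinct.
\end{lemma}

\begin{proof}
In this proof, balls and chemical distances are taken inside $\Lambda$. Let $\sigma_j$ be a strand with $l_j$ edges, let $h_j=\lfloor l_j/2\rfloor$, and let $c_j$ be its vertex at time $h_j$. The ball $\cB(c_j,h_j)$ lies in $f^{-1}(f(\sigma_j))$. These sets are disjoint, so the volumes $V_j$ of the balls satisfy $\sum V_j\le V$.

Choose a nonnegative integer $\rho_j\in[h_j-\sqrt{V_j},h_j]$ whose sphere around $c_j$ has at most $\sqrt{V_j}$ vertices. Let $X_j$ be the union of this sphere and of $\sigma_j\setminus\cB(c_j,\rho_j)$. Close the edges touching $X_j$, except those of $\sigma_j$ and those inside $\cB(c_j,\rho_j)$. The cluster of $\sigma_j$ becomes $\sigma_j\cup\cB(c_j,\rho_j)$.

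We have $\sum|X_j|\le C\sum\sqrt{V_j}\le C\sqrt{mV}$. In the new configuration, $X_j$ is the set of vertices at finite chemical distance at least $\rho_j$ from $c_j$. So the sets $X_j$ can be recovered from the pairs $(c_j,\rho_j)$, for which there are at most $(2V)^{2m}$ choices.
\end{proof}

\begin{lemma}\label{rect}
Let $\Lambda$ be a lattice rectangle with at most $L$ vertices on each side. The probability that it contains a bundle of mass at least $S$, with $m$ strands all having their ends on the boundary of $\Lambda$, is at most $\exp(-\kappa S+CL\sqrt m)$.
\end{lemma}

\begin{proof}
We may assume $1\le m\le4L$, so that Lemma~\ref{seal} costs at most $CL\sqrt m$. Apply it and discard the strands reduced to one vertex. There remain $k\le m$ strands, in distinct clusters of $\Lambda$, with total length at least $S-m$. If $k=0$ the bound is trivial.

Call \textit{ring $j$} the boundary cycle of $\Lambda$ enlarged by $j$ in every direction. Attach an outward straight spoke to each of the $2k$ ends, and number the ends in the cyclic order of the spokes. Start with the \textit{outer arcs} $\{1,2\},\{3,4\},\dots$; with the strands they form disjoint cycles. For $i=1,\dots,k-1$ in turn, do the following. If $2i$ and $2i+1$ lie on different cycles, replace the outer arcs $\{a,2i\}$ and $\{2i+1,2i+2\}$ by the outer arc $\{a,2i+2\}$ and the \textit{inner arc} $\{2i,2i+1\}$. This merges the two cycles. At the end only one cycle remains.

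Inner arcs join consecutive ends, and outer arcs span disjoint intervals. So they can all be drawn disjointly, using the spokes, with the inner arcs on ring $1$ and the outer arcs on ring $2$. Delete one outer arc and extend its two spokes to ring $3$. Along this ring, join them disjointly, in one order or the other, to a fixed vertex on the left side and a fixed vertex on the right side. Add an outward horizontal edge at each of these two vertices.

Open all these connections and close the other edges within distance $5$ of $\Lambda$ that are not edges of $\Lambda$. This costs at most $CL$. We have produced a bridge with fixed ends at chemical distance at least $S-m$, and $\beta(s,\cdot)\ge\kappa s$.
\end{proof}

We now remove the condition on the ends.

\begin{prop}\label{pack}
Let $\Lambda$ be as in Lemma~\ref{rect}, with $L\ge2$. The probability that it contains a bundle of mass at least $S$ with at most $m$ strands is at most
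\[
\exp\bigl(-\kappa'S+CL\sqrt m+Cm\log^2L\bigr).
\]
\end{prop}

\begin{proof}
Shortening the strands, we may assume that the mass is exactly $S\ge1$. Let $X$ be the set of their ends. Shift the dyadic squares of $\Z^2$ by a vector chosen uniformly modulo a power of $2$ in $[L,2L)$. Call a dyadic square \textit{admissible} if it is a single vertex or if its side is at most its distance to $X$. The maximal admissible squares $W$ meeting $\Lambda$ form a Whitney partition. Let $L_W$ be their sides.

Each point of $X$ is a square of the partition. If $v\in W\setminus X$, then
\[
\operatorname{dist}(v,X)/4<L_W\le\operatorname{dist}(v,X).
\]
Hence there are at most $C\min(m,L^24^{-j})$ squares of side $2^j$. In total there are at most $Cm\log L$ squares, and $\sum_WL_W\le CL\sqrt m$.

Cut the strands at the edges between different squares. In $W\cap\Lambda$ we get a bundle with $m_W$ strands and mass $S_W$, whose ends are on the boundary of $W$. For a given vertex $v$, there are at most two possible sides for its square. For each side $2^j$, the probability over the shift that $v$ is on the boundary of its dyadic square is at most $4\cdot2^{-j}$. So some shift gives $\sum_WL_Wm_W\le8S$. By the Cauchy--Schwarz inequality,
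\[
\sum_WL_W\sqrt{m_W}\le C\bigl(SL\sqrt m\bigr)^{1/2}.
\]

There are at most $\exp(Cm\log^2L)$ choices for $X$, the shift and the numbers $m_W,S_W$. For each choice, independence and Lemma~\ref{rect} bound the probability by $\exp(-\kappa S+C(SL\sqrt m)^{1/2})$. The last term in the exponent is at most $(\kappa-\kappa')S+CL\sqrt m$.
\end{proof}

\subsection{Walls in a thin parallelogram}
Let $y=(l,\alpha l)$ with $l>0$ and $|\alpha|\le1$, and let $0<\eps<1$. Let $\Pi$ be a translate of
\[
\{v:\ 0\le v_1\le l,\ |v_2-\alpha v_1|\le\eps l\},
\]
and put $\Pi_n=n\Pi\cap\Z^2$. The \textit{slab} is the union of the columns of $\Z^2$ that meet $\Pi_n$. A \textit{crossing} is a path in the slab joining its first and last columns. A \textit{wall} is a set of closed edges of $\Pi_n$ whose dual edges form a path across the slab.

Let $E_n(m,S)$ be the event that $\Pi_n$ contains a bundle of mass at least $S$ with at most $m$ strands, and two crossings, one above and one below all the strands, on which $f$ takes none of the values it takes on the strands.

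\begin{lemma}\label{wall}
For $m\ge1$, uniformly in $S\ge0$,
\begin{align*}
\log\P\bigl(E_n(m,S)\bigr)&\le-\kappa'S+C\sqrt{\eps m}\,ln+o(n),\\
\log\P\bigl(E_n(m,S),\text{ there is a wall}\bigr)&\le-\kappa'\bigl(S+n\mu(y)\bigr)+C\sqrt{\eps m}\,ln+o(n).
\end{align*}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{seal}, at cost $C\sqrt{\eps m}\,ln+o(n)$. Walls are preserved. The new clusters of the strands avoid the two crossings, so they are also clusters of the slab. Fix one root on each strand, at cost $o(n)$. We are left with the event $E'$ that the clusters of the roots in the slab are distinct, lie in $\Pi_n$, and contain geodesics of total mass at least $S$. For the second bound, $E'$ also requires a wall.

Let $k=\lceil1/\eps\rceil$ and take $k$ translates of $E'$ by consecutive multiples of $\lceil4\eps ln\rceil e_2$. They are independent. The translates of $\Pi_n$ fit into a rectangle $\Lambda$ with the same columns as the slab and with height at most $Cln$. On the intersection of the $k$ events, $\Lambda$ contains a bundle with at most $km$ strands and mass at least $kS$. Proposition~\ref{pack} gives the first bound after taking $k$th roots.

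For the second bound, condition on this intersection. The $k-1$ gaps between the parallelograms are independent of it. Since the dual percolation is subcritical, with probability $1-o(1)$ each gap contains an open crossing.

Condition further on the clusters of the roots. The edges of the slab not touching them then have the product law conditioned on a decreasing event, namely the existence of the walls. Consider the event that these edges contain an open path of length less than $\mu(u-v)-\eps ln$ between some $u,v\in\Lambda$. It is increasing. By the FKG inequality and \eqref{dev}, its conditional probability is $o(1)$.

Therefore, with probability at least $\frac12\P(E')^k$, each gap provides a geodesic of $\Lambda$ of length at least $n\mu(y)-C\eps ln$, joining the ends of its crossing. These geodesics avoid the clusters of the roots, and the walls put them in distinct clusters. Adding them to the bundle, we get from Proposition~\ref{pack}
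\[
k\log\P(E')\le-\kappa'\bigl(kS+(k-1)(n\mu(y)-C\eps ln)\bigr)+Cln\sqrt{k(m+1)}+o(n).
\]
Divide by $k$.
\end{proof}

\subsection{Short open circuits}
Dual vertices are the faces of $\Z^2$. A \textit{dual cluster} is a component of the graph formed by the duals of the closed edges; its \textit{size} is its number of faces. We call it \textit{large} if its size is at least $K_n$. Since $1-p<1/2$, the size of the dual cluster of a given face has an exponential tail \cite[Theorem 6.75]{Gr}. Let $N_n$ be the total size of the large dual clusters meeting $[-n^2,n^2]^2$. Summing over their roots and sizes and using the BK inequality, we get, for some $c>0$ and $n$ large,
\begin{equation}\label{dual}
\mathbb E\,e^{cN_n}\le\sum_{j\ge0}\Bigl(Cn^4\sum_{k\ge K_n}e^{-ck}\Bigr)^j\le2 .
\end{equation}

For a lattice walk $\pi$, let $Y(\pi)$ consist of the open edges of $\pi$ and the open sides of the faces of all dual clusters that cross $\pi$. We will use the following observation twice:
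\begin{equation}\label{bypass}
\text{a dual path that crosses $\pi$ but no edge of $Y(\pi)$ crosses only closed edges.}
\end{equation}
Indeed, it crosses $\pi$ at a closed edge, and so visits one of these dual clusters. From a face of this cluster it can only cross a closed edge, which keeps it in the cluster.

Let $\mu(P)$ denote the $\mu$-length of a simple closed polygon $P$. A closed walk \textit{follows $nP$ within $\eta n$} if it consists of consecutive paths, one for each side $[a,b]$ of $P$, which stay within $\eta n$ of $n[a,b]$ and have their ends within $\eta n$ of $na$ and $nb$.

\begin{lemma}\label{circuit}
Fix $P$, numbers $\eta,A>0$ and a sequence $\delta_n\to0$. For $n$ large, the following holds outside an event of probability $e^{-An}$. If no dual cluster of size greater than $\delta_nn$ comes within $\eta n$ of $nP$, then an open closed walk of length at most $(\mu(P)+\eta)n$ follows $nP$ within $\eta n$.
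\end{lemma}

\begin{proof}
Take $\eps$ much smaller than $\eta$, and use boxes of size $K=K_n$. By \eqref{fewbad} and \eqref{dual}, we may assume that there are $O(n/K)$ bad boxes and that $N_n=O(n)$.

Surround each side of $nP$ by a very thin rectangle, of macroscopic width, which extends slightly beyond both ends of the side. Lengthwise crossings of consecutive rectangles must meet near the common vertex. So it suffices to find, in the rectangle around $n[a,b]$, an open lengthwise crossing of length at most $(\mu(b-a)+C\eps)n$.

Choose a segment parallel to $[a,b]$, slightly longer than the rectangle, at a uniform position in the middle half of its width. The expected number of bad boxes met by the segment is $O(1)$. A large dual cluster $Z$ comes within $CK$ of the segment with probability $O(|Z|/n)$. So the expected total size of the large dual clusters that do so is $O(\delta_nN_n)=o(n)$. Fix a position at which both quantities are at most three times these bounds.

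By \eqref{chain}, there is a walk $\pi$ along the segment, of length at most $(\mu(b-a)+C\eps)n$, with only $O(K)$ closed edges. Hence $|Y(\pi)|\le|\pi|+O(K^2)+o(n)$. If $Y(\pi)$ contained no lengthwise crossing of the rectangle, a dual path would cross the rectangle widthwise without crossing $Y(\pi)$. By \eqref{bypass} it would lie in one dual cluster, which contradicts the assumption.
\end{proof}

\subsection{Proof of \eqref{goal2}}
By Section~\ref{slow} we can fix a finite $A>1-\rate(\cU_n)$. By \eqref{AP} and \eqref{dual}, there is $B\ge2$ such that we may assume $D(0,x_n)\le Bn$ and $N_n\le Bn$. Constants may now depend on $B$. Fix a small $\eps>0$.

\step{1}{Reduction to finitely many macroscopic dual clusters.}
List the large dual clusters meeting $[-3Bn,3Bn]^2$ as $Z_1,Z_2,\dots$, by decreasing size, completing the list with empty sets. The sequence $(|Z_i|/n)_i$ belongs to the set of nonnegative sequences with sum at most $B$, which is compact in the product topology. Let $(v_i)$ be given by the compactness principle, and choose $M$ with $\sum_{i>M}v_i\le\eps$. For any fixed $M'>M$, we may then assume that $\sum_{M<i\le M'}|Z_i|\le2\eps n$.

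Open all the closed edges crossed by $Z_{M+1},\dots,Z_{M'}$. These are boundedly many connected sets, so the cost is at most $C\eps n+o(n)$. The other dual clusters are unchanged. We claim that $D(0,x_n)$ drops by at most $8\eps n$. Let $\pi$ be a new geodesic, and compute $Y(\pi)$ in the old configuration; it has at most $|\pi|+8\eps n$ edges. If $Y(\pi)$ did not connect $0$ to $x_n$, a dual circuit would separate them without crossing $Y(\pi)$. By \eqref{bypass}, this would contradict $0\lra x_n$ in the old configuration.

In the new list, $|Z_{M+1}|\le Bn/M'$. Since $M'$ is arbitrary, a diagonal argument gives $\delta_n\to0$, with $\delta_nn\ge K_n$, such that the events
\[
E_n=\bigl\{(1-8\eps)n\le D(0,x_n)\le Bn,\ N_n\le Bn,\ |Z_{M+1}|\le\delta_nn\bigr\}
\]
satisfy
\begin{equation}\label{red2}
\rate(E_n)\ge\rate(\cU_n)-C\eps>-A .
\end{equation}
Splitting $E_n$ into finitely many cases and decreasing $M$ if necessary, we may assume that $Z_1,\dots,Z_M$ are nonempty.

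\step{2}{A polygonal neighborhood of the walls.}
On $E_n$, choose a geodesic $\gamma$ from $0$ to $x_n$. For $i\le M$, choose a walk in $Z_i$, of length at most $2|Z_i|$, which visits all its faces. By the compactness principle, we may assume that these walks are, after rescaling, $\eta$-close to fixed curves $g_0,g_1,\dots,g_M$. The number $\eta$ will be chosen last. Apply Lemma~\ref{cover} to these curves together with the segment $[0,x]$. Their total duration is at most $3B+1$.

Let $\cW$ be the union of the images of $g_1,\dots,g_M$, and let $\Gamma$ be the component of $\cW\cup[0,x]$ containing $0$. By (iv), a flat cube is either centered on $\Gamma$ or disjoint from $\Gamma$. Let $\mathcal F$ be the set of flat cubes centered on $\Gamma$, and let $\mathcal F_w\subset\mathcal F$ consist of those centered on $\cW$. A cube of $\mathcal F_w$ has a passage of some $g_i$ with $i\ge1$. A cube of $\mathcal F\setminus\mathcal F_w$ has a passage of the segment. Passages are disjoint, so (ii) and (iii) give
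\begin{equation}\label{seg}
\sum_{Q\in\mathcal F\setminus\mathcal F_w}\mu(y_Q)\le\mu(x)+C\eps .
\end{equation}

We describe the construction for a cube $Q\in\mathcal F$ whose axis has slope in $[-1,1]$; for the others, exchange the coordinates. Let $U_Q$ be the set of points of $Q$ at vertical distance at most $3\eps r_Q$ from the axis. By (iii), its interior contains $\Gamma\cap\operatorname{int}Q$. Its $\mu$-perimeter is at most $2\mu(y_Q)+C\eps r_Q$.

By (i), the rest of $\Gamma$ lies on finitely many arcs of total length at most $C\eps$. Cover it by the interiors of finitely many squares centered on it, with total perimeter at most $C\eps$. We take these squares so small that they avoid $\cW\setminus\Gamma$, the flat cubes outside $\mathcal F$, and the cubes $z_Q+(1-\eps)[-r_Q,r_Q]^2$ for $Q\in\mathcal F$. Let $U$ be the union of these squares and of the sets $U_Q$. After adding a tiny square at each point where $\partial U$ touches itself, $\partial U$ is a finite disjoint union of simple closed polygons $P$.

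The set $U$ is connected and contains $\Gamma$ in its interior. It lies in $(-3B,3B)^2$. It avoids the flat cubes outside $\mathcal F$ and, by (iv), the set $\cW\setminus\Gamma$. In particular $\partial U$ is disjoint from $\cW$. By \eqref{seg},
\begin{equation}\label{perim}
\frac12\sum_P\mu(P)\le\mu(x)+\sum_{Q\in\mathcal F_w}\mu(y_Q)+C\eps .
\end{equation}

\step{3}{The levels seen on the boundary.}
Take $\eta$ small. By Lemma~\ref{circuit} and \eqref{red2}, we may assume that each $nP$ is followed within $\eta n$ by an open closed walk $H_P$ of length at most $(\mu(P)+\eta)n$.

Put $f=D(0,\cdot)$ on $\cC(0)$ and $f=-1$ elsewhere, so that $f(\gamma_k)=k$. The set $F_P=f(H_P)$ is an interval of integers. Because $H_P$ is closed, it goes from the minimum of $f$ to the maximum and back, so $|F_P|\le|H_P|/2+1$. With $F=\bigcup_PF_P$, inequality \eqref{perim} yields
\begin{equation}\label{levels}
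|F|\le n\Bigl(\mu(x)+\sum_{Q\in\mathcal F_w}\mu(y_Q)+C\eps\Bigr).
\end{equation}

\step{4}{The other levels are paid for in the cubes.}
Each passage of $g_0$ defines a subpath of $\gamma$ in some $nQ$. There are three cases.

If $Q$ is residual, these subpaths form a bundle in $nQ$ with at most $m_Q$ strands. Call its mass $S_Q$.

If $Q$ is flat and not in $\mathcal F$, it lies in a component of $\R^2\setminus U$. Since $U$ is connected, this component is bounded by a single polygon $P$, which separates it from both $0$ and $x$. The walk $H_P$ has the same winding numbers as $nP$ around $0$, $x_n$ and the points of $nQ$. So $\gamma$ meets $H_P$ both before and after any visit to $nQ$. All the times of such visits therefore belong to the interval $F_P$.

If $Q\in\mathcal F$, let $\Pi$ be the parallelogram centered at $z_Q$ along the axis, with horizontal half-length $(1-10\eps)r_Q$ and vertical half-width $4\eps r_Q$. It lies in $z_Q+(1-6\eps)[-r_Q,r_Q]^2$. The two long sides of $U_Q$ run across $\Pi$, where they belong to sides of polygons $P^+$ and $P^-$, possibly equal. So $H_{P^+}$ and $H_{P^-}$ contain crossings of $\Pi_n$, above and below our subpaths. Trim the subpaths so that they lie in $\Pi_n$; by (iii) this removes a fraction at most $C\eps$ of them. Then remove their vertices with times in $F_{P^+}\cup F_{P^-}$. At most $m_Q+2$ strands remain. If $S_Q$ is their mass, the event $E_n(m_Q+2,S_Q)$ of Lemma~\ref{wall} occurs in $\Pi_n$. If $Q\in\mathcal F_w$, a passage of some $g_i$, $i\ge1$, also provides a wall.

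By (i), all the times of $\gamma$ except $C\eps n$ of them either belong to $F$ or are counted in some $S_Q$. With \eqref{levels}, this gives
\begin{equation}\label{budget}
\sum_QS_Q+n\sum_{Q\in\mathcal F_w}\mu(y_Q)\ge n\bigl(1-\mu(x)-C\eps\bigr).
\end{equation}

\step{5}{Conclusion.}
There are polynomially many choices for $(S_Q)$. For each choice, the events found in Step~4 depend on disjoint cubes, so they are independent. Apply Proposition~\ref{pack} to the residual cubes and Lemma~\ref{wall} to the cubes of $\mathcal F$. By (ii), the errors add up to at most
\[
Cn\sum_{Q\ \rm residual}r_Q\sqrt{m_Q}+Cn\sum_{Q\in\mathcal F}r_Q\sqrt{\eps m_Q}+o(n)\le C\sqrt\eps\,n .
\]
So \eqref{red2} and \eqref{budget} give
\[
\rate(\cU_n)\le-\kappa'\bigl(1-\mu(x)\bigr)+C\sqrt\eps .
\]
Let $\eps\to0$ and then $\kappa'\to\kappa$. This proves \eqref{goal2}, and completes the proofs of Theorems~\ref{main} and~\ref{planar}.\qed

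\section{The large deviation principle: Proof of Theorem~\ref{ldp}}\label{sldp}

Since $\P(0\lra x_n)\ge\P(0\in\cC_\infty)^2$, the conditioning does not affect exponential rates. Let $\underline a(t)$ and $\overline a(t)$ be the lower and upper limits of $-\frac1n\log\P(D(0,x_n)\le tn)$. Both are nonincreasing in $t$.

For $N$ much larger than $n$, we can go from $0$ to $x_N$ by $\lfloor N/n\rfloor$ translates of the event $\{D(0,x_n)\le tn\}$, followed by an open path of length $N\|x-x_n/n\|_1+o(N)$. The FKG inequality then gives $\overline a(t')\le\underline a(t)$ whenever $t'>t$. We may thus define
\[
J^-(t)=\lim_{t'\downarrow t}\underline a(t')=\lim_{t'\downarrow t}\overline a(t').
\]
This function is nonincreasing and right-continuous, hence lower semicontinuous. Concatenating two events in the same way shows that it is convex. It is infinite for $t<\|x\|_1$, and opening a shortest lattice path shows that it is finite for $t\ge\|x\|_1$. By Proposition~\ref{GM}, it is positive for $t<\mu(x)$ and vanishes at $\mu(x)$. It is therefore strictly decreasing on $[\|x\|_1,\mu(x)]$.

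Let $J_x$ equal $J^-$ on $(-\infty,\mu(x)]$ and $J(\cdot,x)$ on $[\mu(x),\infty)$. By Lemma~\ref{IJ}, its level sets are compact. The upper bound for closed sets follows from the bounds for the two tails, namely $\underline a\ge J^-$ and Theorem~\ref{main}.

For the lower bound, take $t$ with $J_x(t)<\infty$ and $\delta>0$. If $t\ge\mu(x)$, then $J(t+\delta,x)>J(t,x)$, so Theorem~\ref{main} gives
\[
\P\bigl(tn\le D(0,x_n)<(t+\delta)n\bigr)=e^{-nJ(t,x)+o(n)}.
\]
If $t<\mu(x)$, then $\overline a(t+\delta)\le J^-(t)<J^-(t-\delta)\le\underline a(t-\delta)$, so
\[
\P\bigl((t-\delta)n<D(0,x_n)\le(t+\delta)n\bigr)\ge e^{-nJ^-(t)+o(n)}.
\]
This is the lower bound for open sets.\qed

\end{document}
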